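\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\eps{{\varepsilon}}
\def\E{\mathbb{E}}
\def\F{\mathcal{F}}
\def\DT{\mathop{\mathrm{DT}}}
\def\conv{\mathop{\mathrm{conv}}}

\begin{document}
\title{On Kinetic Delaunay Triangulations:\\ A Tight Bound for Three Co-Circularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider $n$ points that move continuously in the plane, no four of which become co-circular more than three times. We show that the largest possible number of edge flips in their Delaunay triangulation is $\Theta(n^2\alpha(n))$, where $\alpha$ is the inverse Ackermann function. The upper bound replaces Rubin's bound of $O(n^{2+\eps})$ and dispenses with his restriction on collinear triples. It implies that points moving along straight lines at unit speed cause $O(n^2\alpha(n))$ discrete changes. If no four points become co-circular more than twice, the answer is $\Theta(n^2)$.
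\end{abstract}

\section{Introduction}

\noindent{\bf Delaunay triangulations.}
Two points of a finite planar set $P$ are adjacent in its Delaunay triangulation $\DT(P)$ when they lie on the boundary of a disc whose interior avoids $P$. If the points move, $\DT(P)$ changes in two ways. An edge is flipped when four points reach the boundary of an empty disc; this is a {\it Delaunay co-circularity}. A triangle is created or destroyed when three points become collinear on the boundary of the convex hull. The number of these changes governs the cost of maintaining $\DT(P)$ or the dual Voronoi diagram.

\smallskip
\noindent{\bf The kinetic setting: Previous work.}
Estimating this number is Problem 2 of \cite{TOPP}. Suppose that each quadruple is co-circular at most $s$ times, and let $\lambda_s(n)$ be the maximum length of an $(n,s)$-Davenport--Schinzel sequence. Fu and Lee \cite{FL} and Guibas, Mitchell and Roos \cite{GMR} gave nearly cubic upper bounds, against a quadratic lower bound \cite{SA}. Rubin proved a bound of $O(n^{2+\eps})$, first for $s=2$ \cite{Ru13} and then for $s=3$ \cite{Ru15}, provided that each triple is collinear at most twice. The second result covers straight-line motion at unit speed. To our knowledge these are the best published bounds.

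\smallskip
\noindent{\bf Our result.}
We determine the order of magnitude in both of Rubin's settings. For $s=2,3$ the maximum number of Delaunay co-circularities is $\Theta(n\lambda_s(n))$, that is, $\Theta(n^2)$ and $\Theta(n^2\alpha(n))$, respectively. The upper bounds assume nothing about collinearities, and the lower bounds use none. For unit speed motions we obtain $O(n^2\alpha(n))$ discrete changes in total.

Our lower bound uses variable speeds, so it remains open whether the factor $\alpha(n)$ is needed for unit speed motions. We do not treat $s\ge4$.

\smallskip
\noindent{\bf Proof ingredients.}
All but $O(n^2)$ flips open a {\it gap}, an interval during which a former edge is absent and after which it returns. Following Rubin \cite{Ru13,Ru15}, we ask whether the gap survives when most points are deleted, and we use the sampling technique of Clarkson and Shor \cite{CS}. We work with a nested sequence of samples, and the {\it level} of a gap records the smallest sample in which it survives.

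The main geometric fact is that a bounded set of points cannot cause $s$ gaps for every edge of a large complete bipartite graph. On the other hand, the history of the neighbours of a point is a planar structure, and planar separators show that nearby edges do have their gaps caused by the same few points. Together, these facts leave only $O(\alpha(n))$ gaps of positive level per edge, apart from a small fraction of the total. This last count adapts the method of stabbing gaps by a sparse family of tuples \cite{AKNSS,Niv}, together with Tarjan's analysis of path compression \cite{Tar,CLRS}. A separate argument, based on small non-planar subgraphs \cite{KP}, shows that gaps of level zero cannot dominate.

\smallskip
\noindent{\bf The roadmap.}
Section \ref{Sec:Prelim} states the results and sets up the samples. Section \ref{Sec:Reduce} reduces the problem to gaps of positive level, and Section \ref{Sec:Deep} counts them. Two auxiliary theorems are proved in Sections \ref{Sec:Grid} and \ref{Sec:Runs}, and the lower bound in Section \ref{Sec:Lower}.

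\section{Geometric Preliminaries}\label{Sec:Prelim}

\noindent{\bf Delaunay co-circularities.}
We adopt the general position assumptions of \cite{Ru15}. Points never coincide and no four are ever collinear. Co-circularities occur at distinct times, and in each of them a point passes from one side of the circle to the other. When collinearities are counted, the same is assumed of them. Let $N_s(n)$ be the maximum number of Delaunay co-circularities over all continuous motions of $n$ points in which each quadruple is co-circular at most $s$ times.

\begin{theorem}\label{Thm:Main}
We have $N_3(n)=\Theta(n^2\alpha(n))$ and $N_2(n)=\Theta(n^2)$. The lower bounds are attained by motions in which no three points are ever collinear. If each triple is collinear at most $s$ times, then the upper bound on $N_s(n)$, for $s=2,3$, also holds for the total number of discrete changes of $\DT(P)$.
\end{theorem}

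For straight-line motion at unit speed, the co-circularity and collinearity determinants have degrees at most $3$ and $2$ in the time \cite[Appendix A]{Ru15}. Hence such motions cause $O(n^2\alpha(n))$ discrete changes.

From now on $s\in\{2,3\}$. Put $\beta(n)=1$ if $s=2$, and $\beta(n)=\alpha(n)$ if $s=3$.

\paragraph{Passing to the sphere.}
Project $P$ stereographically onto a sphere in $\mathbb R^3$, so that co-circular quadruples become coplanar. Let $\chi(\cdot,\cdot,\cdot,\cdot)$ be the orientation sign of a quadruple, and call its vanishing an {\it event}. For the upper bound, $P$ is any set of distinct points moving continuously on the sphere during $[0,1]$, such that each quadruple has at most $s$ events, each event changes the sign, and the events occur at distinct times in $(0,1)$.

For $Q\subseteq P$ with $|Q|\ge4$, let $D(Q)$ be the graph of edges of $\conv Q$. Between events it is a planar triangulation with vertex set $Q$. A {\it flip} of $Q$ is an event of four points of $Q$ whose plane has the rest of $Q$ on one side. The graph $D(Q)$ changes only at flips. If $|Q|\ge5$, a flip exchanges the two diagonals of its quadrilateral.

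We shall prove that $P$ has $O(n^2\beta(n))$ flips. This suffices, because every Delaunay co-circularity is a flip. If the pole of the projection is added as a stationary point, then collinearities become events and hull collinearities become flips, which gives the last assertion of Theorem \ref{Thm:Main}.

A point {\it sees} a facet if it lies strictly on the outer side of its plane. We write $Q+a$ for $Q\cup\{a\}$ and $Q+ab$ for $Q\cup\{a,b\}$. The following facts are standard.
\begin{itemize}
\item[(F1)] If $ab\in D(Q)$ and $a,b\in Q'\subseteq Q$, then $ab\in D(Q')$.
\item[(F2)] If $a,b\in Q$ and $ab\notin D(Q)$, then $ab\notin D(X+ab)$ for some triple $X\subset Q$. (Project along $ab$ and apply Carath\'eodory's theorem.)
\item[(F3)] If $a\notin Q$ and $b\in Q$, then $ab\in D(Q+a)$ exactly when $a$ sees a facet of $\conv Q$ incident to $b$.
\end{itemize}

\paragraph{Gaps.}
An {\it appearance} of a pair $ab$ is a maximal time interval in which $ab\in D(P)$. A {\it gap} is the closed interval between two consecutive appearances. A set $X$ {\it blocks} the gap if $ab\notin D(X+ab)$ at some time in it. The next theorem is proved in Section \ref{Sec:Grid}.

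\begin{theorem}[Grid Theorem]\label{Thm:Grid}
There is a constant $q$ for which the following is impossible: $A,B,X\subset P$ are pairwise disjoint, $|A|=|B|=q$, $3\le|X|\le10$, and $X$ blocks $s$ distinct gaps of every pair in $A\times B$.
\end{theorem}

\paragraph{Random samples.}
Among all motions with at most a given number of points, choose one that maximizes the number of flips divided by the square of the number of points. It suffices to bound this ratio. So we assume that $P$ has $n$ points and $N$ flips, and that
\begin{equation}\label{Eq:Extremal}
\text{every $m$-point subset of $P$ has at most $N(m/n)^2$ flips.}
\end{equation}
We may also assume that $N\ge n^2$ and that $n$ exceeds any prescribed constant.

Put $\eta=1/(400q)$. Let $k^*\ge4^{1/\eta}$ be a large constant, to be fixed at the end of Section \ref{Sec:Deep}. Until then, implied constants do not depend on $k^*$. Choose $L$ and real numbers $k_0,\dots,k_L$ with
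$$
k_0=1,\qquad k^*\le k_1<(k^*)^{1+\eta},\qquad k_{j+1}=k_j^{1+\eta}\ \ (1\le j<L),\qquad k_L=n,
$$
and put $\rho_j=k_{j+1}/k_j$. Order $P$ at random. Let $R_0=P$, and for $j\ge1$ let $R_j$ consist of the first $\lceil4n/k_j\rceil$ points. In particular, $|R_L|=4$.

Let $a,b\notin R_1$. A {\it $j$-episode} of $ab$ is a maximal interval in which $ab\in D(R_j+ab)$. The {\it level} of a gap of $ab$ is the largest $j$ such that $R_j$ blocks it, and the gap is {\it deep} if its level is positive. Let $Y$ be the total number of deep gaps of pairs disjoint from $R_1$.

\paragraph{Cells and corners.}
We use the following form of the Clarkson--Shor bound \cite{CS}. Consider configurations $\Delta$, each having a defining set of at most six elements and a conflict list $K_\Delta$, both contained in a ground set of size $m$. Call $\Delta$ {\it present} in a subset that contains its defining set and avoids $K_\Delta$. Suppose that at most $F$ configurations are present in any subset of size at most $r$. Then, for fixed $c\ge0$, the configurations present in a random $r$-subset satisfy $\E\sum|K_\Delta|^c=O((m/r)^cF)$.

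A {\it cell} of $Q$ consists of an edge of $\conv Q$, its two facets, and a maximal time interval, the {\it lifetime}, during which these persist. Its conflict list consists of the points that see one of the two facets at some time in the lifetime. A cell is defined by its four vertices and by at most two further points, which take part in the flips that delimit the lifetime. It is a cell of exactly those subsets in which it is present. Each flip creates $O(1)$ cells, so by (\ref{Eq:Extremal}) an $m$-point subset has $O(N(m/n)^2)$ cells.

For $j\ge1$ and $a\notin R_j$, a {\it $j$-corner of $a$} is a cell of $R_j+a$ whose edge is incident to $a$. Summing over the cells $\Delta$ of $R_j$, and over the $j$-corners $\gamma$ of all points $a\notin R_j$, we have
\begin{equation}\label{Eq:Moments}
\E\sum_\Delta|K_\Delta|^c=O(Nk_j^{c-2}),\qquad \E\sum_\gamma|K_\gamma|^c=O(Nk_j^{c-1}).
\end{equation}
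For the second estimate, put $r=|R_j|$. The expectation equals $2(n-r)/(r+1)$ times the corresponding expectation for the cells of a random $(r+1)$-subset.

If $j<i$ and $R_i$ is given, any other point lies in $R_j$ with probability $O(1/k_j)$. So the $i$-corners satisfy
\begin{equation}\label{Eq:Mixed}
\E\sum_\gamma|K_\gamma\cap R_j|=O(N/k_j).
\end{equation}

\paragraph{Arcs.}
Fix a time and $a\notin R_i$, and project stereographically from $a$. The convex hull of the image of $R_i$ is a polygon $\Pi$. Its sides correspond to the facets of $\conv(R_i+a)$ at $a$, and its vertices to the current $i$-corners of $a$. For another point $b\notin R_i$, we have $ab\in D(R_i+ab)$ exactly when the image of $b$ is outside $\Pi$. The corners incident to the sides seen by $b$ then form a path, the {\it arc} of $b$ at $a$. Its {\it ends} $b^-$ and $b^+$, in clockwise order, are the corners at the two vertices of tangency.

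Suppose that $a,b,u,v\notin R_i$ form a flip of $R_i\cup\{a,b,u,v\}$ with diagonals $ab$ and $uv$. The images of $u,b,v$ lie in this order on a line that misses $\Pi$. As a point travels along this line, both of its tangency vertices advance monotonically, and its arc always contains a vertex nearest to the line. After naming $u$ and $v$ suitably, the ends are therefore ordered along the boundary of $\Pi$ as
\begin{equation}\label{Eq:Order}
u^-\le b^-\le v^-\le u^+\le b^+\le v^+.
\end{equation}

\section{From Delaunay Co-Circularities to Deep Gaps}\label{Sec:Reduce}

We first divide the corners of each point into small pieces, in such a way that most flips can be located in a single piece. This construction is also used in Section \ref{Sec:Deep}.

\paragraph{Pieces.}
Fix $0\le j<i\le L$ and put $\rho=\rho_j$. The {\it $(j,i)$-division} of the $i$-corners is defined as follows. If $i=j+1$, call a corner $\gamma$ {\it heavy} when $|K_\gamma\cap R_j|>\rho^2$. If $i>j+1$, no corner is heavy.

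The current non-heavy corners of a point $a$ form a cyclic list. Join two of them if they are ever consecutive in this list, or if one replaces the other at the same vertex of $\Pi$. The resulting graph is planar. Indeed, we can draw it while keeping the current list on the outer face. An insertion adds a vertex joined to its two neighbours, a deletion adds an edge between the two neighbours, and a replacement is an insertion followed by a deletion.

From a planar graph with $m$ vertices one can delete $O(m/\sqrt r)$ vertices so that every remaining component has at most $r$ vertices \cite{LT}. Do this with $r=\rho^{20}$. Call the deleted corners {\it separators} and the components {\it pieces}. A corner is {\it marked} if it is heavy or a separator.

The {\it list} $V(\pi)$ of a piece $\pi$ contains the three vertices other than $a$ of each corner $\gamma\in\pi$. If $i=j+1$, it also contains $K_\gamma\cap R_j$ for each such $\gamma$. Thus $V(\pi)\subseteq R_j$ and $|V(\pi)|\le2\rho^{22}$.

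Whenever $\gamma$ is a marked corner of $a$ and $b\in K_\gamma$, we give the pair $\{a,b\}$ at most eight {\it cuts}. These are the endpoints of the lifetime of $\gamma$, and the times in it when $b$ crosses the plane of a facet of $\gamma$. Removing the cuts splits the $i$-episodes of the pair into {\it stages}. An $i$-episode is {\it intact} if its closure contains no cut. The number of stages in non-intact episodes is at most twice the number of cuts.

\begin{lemma}\label{Lemma:Cuts}
The $(j,i)$-division has the following properties.\\
\indent(a) The expected number of cuts is $O(N\rho^{-1/2})$. The expected number of those that come from separators is $O(N\rho^{-5})$.\\
\indent(b) During a stage of $ab$, each end of the arc of $b$ at $a$ stays at one marked corner or inside one piece.\\
\indent(c) During an intact episode of $ab$, the whole arc stays inside one piece.
\end{lemma}

\begin{proof}
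By (\ref{Eq:Moments}) and the Cauchy--Schwarz inequality, a random collection of $i$-corners of expected size $O(\theta N/k_i)$ satisfies $\E\sum|K_\gamma|=O(\theta^{1/2}N)$. For separators we can take $\theta=\rho^{-10}$. For heavy corners, (\ref{Eq:Mixed}) gives $\theta=\rho^{-1}$. This proves (a).

An end changes only by moving to a neighbouring corner, or to the corner that replaces it at the same vertex. It can reach or leave a marked corner only at a cut. This proves (b). In an intact episode the arc never contains a marked corner, so (c) follows.
\end{proof}

\paragraph{Regular flips.}
For $0\le j<L$, a {\it $j$-flip} is a flip of some set $R_j+ab$ in which $ab$ is a distinguished diagonal. If $j\ge1$ we require $a,b\notin R_1$. We denote the other diagonal by $uv$.

There are $2N$ $0$-flips. If $j\ge1$, then $uv$ is an edge of $D(R_j)$ at the time of the flip, and we say that the flip {\it belongs} to the current cell $\Delta$ of this edge. The plane of the flip touches $\conv R_j$ only along $uv$, so $a,b\in K_\Delta$. Hence at most $3|K_\Delta|^2$ $j$-flips belong to $\Delta$, and by (\ref{Eq:Moments}) the expected number of $j$-flips is $O(N)$.

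A $j$-flip is {\it regular} if none of its four points lies in $R_{j+1}$ and, in the $(j,j+1)$-division, at the time of the flip,
\begin{itemize}
\item some piece $\pi_a$ of $a$ contains an end of each of the arcs of $b,u,v$, and
\item some piece $\pi_b$ of $b$ contains an end of each of the arcs of $a,u,v$.
\end{itemize}
We fix such pieces for each regular flip. Note that $u,v\in V(\pi_a)\cap V(\pi_b)$.

\begin{lemma}\label{Lemma:Regular}
The expected number of irregular $j$-flips is $O(N/\rho_j)$.
\end{lemma}

\begin{proof}
Put $\rho=\rho_j$, condition on $R_1,\dots,R_j$, and fix a $j$-flip. The probability that one of its points lies in $R_{j+1}$ is $O(1/\rho)$. Otherwise $R_{j+1}$ is a uniformly random subset, of its size, of $Q=R_j\setminus\{a,b,u,v\}$.

Apply the Clarkson--Shor bound on the ground set $Q$ to those potential corners of $a$ that are alive at the time of the flip and for which one of $b,u,v$ then sees exactly one of the two facets. At most six of them are present in any subset. Hence the six ends in (\ref{Eq:Order}) have $O(\rho)$ conflicts in $R_j$ in expectation, and the probability that one of them is heavy is $O(1/\rho)$. These cases account for $O(N/\rho)$ flips in expectation.

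Now suppose that no end is heavy. If the path $[b^-,u^+]$ contains no separator, then $b^-,v^-,u^+$ lie in one piece. If $[v^-,b^+]$ contains none, then $v^-,u^+,b^+$ lie in one piece. So the condition at $a$ can fail only if the first separator in the arc of $b$ is in conflict with $u$, and the last one is in conflict with $v$.

These two separators stay the same between consecutive cuts of $ab$ that come from separators. They are not heavy, so each such interval contains at most $3\rho^4$ failing flips. By Lemma \ref{Lemma:Cuts}(a), the expected total is $O(N/\rho)$. The condition at $b$ is symmetric.
\end{proof}

\paragraph{The reduction.}
The following theorem is proved in Section \ref{Sec:Runs}.

\begin{theorem}\label{Thm:Runs}
For each $0<\eps<1$ there is a constant $C_\eps$ with the following property. Let $\F$ be a set of flips of $P$. For each point, let the flips of $\F$ containing it be partitioned into {\em groups} of size at most $Z$. For each pair, let the flips of $\F$ containing it be partitioned into {\em runs}, so that\\
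\indent(i) each run of $ab$ lies in one group of $a$ and in one group of $b$, and\\
\indent(ii) no moment lies in the time spans of more than four runs of the same pair.\\
If there are $S$ runs altogether, then $|\F|\le C_\eps Z^\eps S$.
\end{theorem}

Let $\F$ consist of the flips of $P$ that are regular $0$-flips for both choices of the diagonal. By Lemma \ref{Lemma:Regular}, $\E|\F|\ge N/2$ if $k^*$ is large. Each flip of $\F$ has a piece at each of its four points. Group the flips containing $a$ according to their piece at $a$. The other three points of such a flip lie in the list of that piece, so we may take $Z=24k_1^{66}$.

If $ab$ is any of the six pairs of a flip of $\F$, then the flip occurs in a stage of $ab$ in the $(0,1)$-division. Let a run consist of the flips in one stage that have the same pieces at $a$ and at $b$. By Lemma \ref{Lemma:Cuts}(b), each stage gives at most four runs.

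The $1$-episode around such a flip contains an appearance of $ab$, and at most $Y+n^2$ $1$-episodes contain appearances. Lemma \ref{Lemma:Cuts}(a) thus gives $\E S=O(\E Y+n^2+Nk_1^{-1/2})$. Theorem \ref{Thm:Runs} with $\eps=\eta/264$ now yields
\begin{equation}\label{Eq:Reduction}
N=O\left(k_1^{\eta/4}\left(\E Y+n^2+Nk_1^{-1/2}\right)\right).
\end{equation}

\section{The Number of Deep Gaps}\label{Sec:Deep}

\begin{proposition}\label{Prop:Deep}
$\E Y=O\left(n^2\beta(n)+Nk_1^{-\eta/2}\right)$.
\end{proposition}

If $ab$ leaves or enters $D(R_j+ab)$ by a flip whose other diagonal is $uv$, we call $u,v$ the {\it killers} in that flip. The flip occurs in the subset $R_L\cup\{a,b,u,v\}$ as well. So, if it lies in a gap of $ab$, then $R_L+uv$ blocks that gap.

Define $A_0(x)=x+1$ and $A_{c+1}(x)=A_c^{(x+1)}(x)$, where the superscript denotes iteration. Let $\bar\alpha$ be the least $c$ with $A_c(1)>L$, so that $\bar\alpha=O(\alpha(n))$. For $1\le j<L$, put
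$$
U_j=\{A_c^{(m)}(j)\mid 0\le c\le j,\ 1\le m\le j\}\cap[j+1,L].
$$
This set contains $j+1$ and has $O(j^2)$ elements.

\subsection{Gaps with shared killers}

Fix $1\le j<L$, and put $k=k_j$ and $\rho=\rho_j=k^\eta$. Let $\Delta$ be a cell of $R_j$ whose edge $uv$ is disjoint from $R_{j+1}$, and let $a\in K_\Delta$ and $i\in U_j$. Consider the times in the lifetime of $\Delta$ at which $auv$ is a facet of $\conv(R_j+a)$. Let $\Gamma_\Delta(a,i)$ be the set of $i$-corners of $a$ that are ends of the arc of $u$ or of $v$ at such times. Let $V_\Delta(a)$ be the union of the lists of all pieces that meet $\Gamma_\Delta(a,i)$ in the $(j,i)$-division, over all $i\in U_j$.

A regular $j$-flip with diagonal $ab$, belonging to $\Delta$, is {\it caught} if there is a nonempty set $X\subseteq V_\Delta(a)\cap V_\Delta(b)$ of at most six points such that $X\cup R_L$ blocks $s$ distinct gaps of $ab$.

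\begin{lemma}\label{Lemma:Caught}
The expected number of caught $j$-flips is $O(jN\rho^{-1/2})$.
\end{lemma}

\begin{proof}
We first bound $\nu_\Delta=\sum_{i\in U_j}\sum_a|\Gamma_\Delta(a,i)|$. The triangle $auv$ is a facet exactly when $a$ sees exactly one facet of $\Delta$, so the times considered above form $O(1)$ intervals. Thus $|\Gamma_\Delta(a,i)|$ is at most a constant plus the number of changes of the ends of $u$ and $v$ within these intervals.

At any moment the edge $au$ lies in at most two facets, so a change of an end of $u$ at $a$ is counted for at most two cells. An $i$-corner $\gamma$ becomes an end of $u$ only $O(1)$ times, and only if $u\in K_\gamma$. Therefore
$$
\sum_{\Delta,a}|\Gamma_\Delta(a,i)|=O\Big(\sum_\Delta|K_\Delta|+\sum_\gamma|K_\gamma\cap R_j|\Big).
$$
By (\ref{Eq:Moments}) and (\ref{Eq:Mixed}), $\E\sum_\Delta\nu_\Delta=O(j^2N/k)$.

Call $\Delta$ {\it large} if $|K_\Delta|>k\rho$ or $\nu_\Delta>k\rho$. The expected number of large cells is $O(j^2N/(k^2\rho))$. By Cauchy--Schwarz and (\ref{Eq:Moments}) with $c=4$, the expected number of $j$-flips belonging to them is $O(jN\rho^{-1/2})$.

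Suppose that $\Delta$ is not large. Then $\sum_a|V_\Delta(a)|\le2k\rho^{23}$. So at most $2k/\rho^2$ points $a$ have $|V_\Delta(a)|>\rho^{25}$, and they account for $O(k^2/\rho)$ flips.

For each other caught flip, write $X$ as a sequence of six points, with repetitions if necessary. Colour the ordered pair $(a,b)$ by the positions of these points in $V_\Delta(a)$ and in $V_\Delta(b)$. There are at most $\rho^{300}$ colours. Within one colour, $X$ is determined by $a$ alone, and also by $b$ alone. It is therefore constant on any complete bipartite subgraph. Since $X\cup R_L\subseteq R_1$ and $a,b\notin R_1$, Theorem \ref{Thm:Grid} shows that no colour class contains $K_{q,q}$.

By the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST}, each class has $O((k\rho)^{2-1/q})$ pairs. As $k^{1/q}=\rho^{400}$, only $O(k^2/\rho)$ caught flips belong to $\Delta$. The expected number of cells is $O(N/k^2)$, and the lemma follows.
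\end{proof}

We shall recognize caught flips by means of the next lemma.

\begin{lemma}\label{Lemma:Killers}
Let $f$ be a regular $j$-flip with diagonal $ab$, belonging to $\Delta$. Then $V_\Delta(a)\cap V_\Delta(b)$ contains\\
\indent(a) the killers in every regular $j$-flip of $ab$ that has the same pieces $\pi_a,\pi_b$ as $f$, and\\
\indent(b) the killers in the flips that begin and end the $i$-episode around $f$, whenever $i\in U_j$ and this episode is intact in the $(j,i)$-division.
\end{lemma}

\begin{proof}
By symmetry it suffices to consider $V_\Delta(a)$. At the time of $f$, the triangle $auv$ is a facet of $\conv(R_j+a)$. The piece $\pi_a$ contains an end of $u$, so $V(\pi_a)\subseteq V_\Delta(a)$. This gives (a).

In (b), the arc of $b$ stays in one piece $\pi$ throughout the episode. By (\ref{Eq:Order}), $\pi$ contains the end $u^+$ at the time of $f$, so $V(\pi)\subseteq V_\Delta(a)$. Near an endpoint of the episode with killers $u',v'$, the point $b$ sees the facet $au'v'$. Hence $u',v'\in V(\pi)$.
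\end{proof}

\subsection{Proof of Proposition \ref{Prop:Deep}}

Each pair has $O(1)$ gaps of level $L$, because $|R_L|=4$. For each gap of level $1\le j<L$, choose a $j$-flip of its pair inside the gap. The whole gap lies in one $(j+1)$-episode. We discard gaps in three steps. At level $j$, each step discards $O(j^2N\rho_j^{-1/2})$ gaps in expectation. Since $\rho_{j+1}=\rho_j^{1+\eta}$, the total is $O(N\rho_1^{-1/2})=O(Nk_1^{-\eta/2})$.

\medskip
\noindent{\bf Step 1.} Discard the gaps whose chosen flip is irregular or caught. Lemmas \ref{Lemma:Regular} and \ref{Lemma:Caught} bound their number.

Consider the remaining gaps of level $j$ whose flips lie in one stage of the $(j,j+1)$-division. By Lemma \ref{Lemma:Cuts}(b), their pieces $(\pi_a,\pi_b)$ take at most four values. If $s$ of the gaps shared a value, their flips would be caught, by Lemma \ref{Lemma:Killers}(a). So each stage has at most eight remaining gaps.

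\medskip
\noindent{\bf Step 2.} Discard the gaps of level $j$ whose $(j+1)$-episode is not intact in the $(j,j+1)$-division. Their number is at most sixteen times the number of cuts.

Let $g$ be a remaining gap of level $j$. If some later gap has a higher level, then the episode around $g$ ends in the first such gap. The symmetric statement holds for earlier gaps. We now apply Lemma \ref{Lemma:Killers}, recalling that the flip of $g$ is not caught.

If $s=2$, the pair has no gap of level higher than $j$. All its remaining gaps then have the same level and lie in one intact episode. There are at most eight of them, and the proof is complete.

If $s=3$, there cannot be gaps of higher level on both sides of $g$. Call a gap {\it initial} if no earlier gap has a higher level. By the symmetry of time, it suffices to count the remaining initial gaps. Those of level $j$ lie in the $(j+1)$-episode containing the first appearance, so a pair has at most eight of them.

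\medskip
\noindent{\bf Step 3.} Discard the initial gaps of level $j$ whose $i$-episode is not intact in the $(j,i)$-division, for some $i\in U_j$. By Lemma \ref{Lemma:Cuts}(a), their expected number is $O(j^2N\rho_j^{-1/2})$.

\medskip
Fix a pair, and let $h_1<\dots<h_M$ be the levels of its remaining initial gaps. We claim that
\begin{equation}\label{Eq:Avoid}
U_{h_\mu}\cap(h_{\mu+1},h_M]=\emptyset\qquad(1\le\mu<M).
\end{equation}
Suppose that $i$ lies in this set, and let $g$ be a remaining initial gap of level $h_\mu$. Its $(h_\mu+1)$-episode ends in the first gap of level above $h_\mu$. That gap has level at most $h_{\mu+1}$, since there is an initial gap of level $h_{\mu+1}$. The $i$-episode of $g$ ends in a gap of level at least $i>h_{\mu+1}$. Together with $g$, these are three distinct gaps. By Lemma \ref{Lemma:Killers} the flip of $g$ is caught, a contradiction.

For $\mu<M$, let $c_\mu$ be the largest $c$ with $A_c(h_\mu)\le h_M$. Then $0\le c_\mu<\bar\alpha$. Suppose that $h_\mu\ge\bar\alpha$ and $\mu+1<M$. Put $c=c_\mu$, and take the largest $m$ such that $i=A_c^{(m)}(h_\mu)\le h_M$. The maximality of $c$ gives $1\le m\le h_\mu$, so $i\in U_{h_\mu}$. By (\ref{Eq:Avoid}) we have $i\le h_{\mu+1}$. Hence $A_c(h_{\mu+1})\ge A_c(i)>h_M$, which means that $c_{\mu+1}<c_\mu$.

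Fewer than $\bar\alpha$ of the levels are below $\bar\alpha$, so $M\le2\bar\alpha$. Each pair thus retains $O(\alpha(n))$ gaps. $\Box$

\paragraph{Wrap up.}
Substituting Proposition \ref{Prop:Deep} into (\ref{Eq:Reduction}) gives
$$
N\le C\left(k_1^{\eta/4}n^2\beta(n)+k_1^{-\eta/4}N\right),
$$
where $C$ does not depend on $k^*$. Choose $k^*$ so large that $C(k^*)^{-\eta/4}\le1/2$. Since $k_1<(k^*)^{1+\eta}$, we get $N=O(n^2\beta(n))$. This proves the upper bounds of Theorem \ref{Thm:Main}, given Theorems \ref{Thm:Grid} and \ref{Thm:Runs}.

\section{Proof of Theorem \ref{Thm:Grid}}\label{Sec:Grid}

Suppose that $A,B,X$ exist for a sufficiently large $q$, and order $A$ and $B$ arbitrarily. For each $(a,b)\in A\times B$, choose times $\tau_0(a,b)<\dots<\tau_s(a,b)$ at which $ab\in D(P)$, such that $X$ blocks a gap between any two consecutive ones. Choose all these times distinct, and different from the times of events.

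We repeatedly replace $A$ and $B$ by subsets whose sizes tend to infinity with $q$. For this we use Ramsey's theorem and its product form \cite{GRS}: if the $2\times2$ subgrids of a large grid are coloured with boundedly many colours, then some large subgrid is monochromatic.

\paragraph{Phases.}
We may assume that the order of $\tau_i(a,b)$ and $\tau_{i'}(a',b')$ depends only on $i,i'$ and on how $a,b$ compare with $a',b'$. Fix $1\le i\le s$, and consider the intervals $I(a,b)=[\tau_{i-1}(a,b),\tau_i(a,b)]$. Say that they are {\it sorted by $A$} if, possibly after reversing the order of $A$, the interval $I(a,b)$ precedes $I(a',b')$ whenever $a<a'$.

We claim that the intervals have a common interior point, or are sorted by $A$, or are sorted by $B$. If the first alternative fails, then every $2\times2$ subgrid contains two disjoint intervals. For intervals, $I<I'$ and $J<J'$ imply $I<J'$ or $J<I'$. Apply this to two $2\times2$ subgrids, one of which precedes the other in both orders. It follows that $I(a,b)$ and $I(a',b')$ are disjoint whenever $a<a'$ and $b<b'$. In the same way they are disjoint whenever $a<a'$ and $b>b'$. If $I(a,b)$ comes first in both cases, or in neither, then the intervals are sorted by $A$; the case $b=b'$ follows by transitivity. Otherwise they are sorted by $B$.

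For each $i$ of the first kind, choose a common interior point that is not an event. These points split $[0,1]$ into {\it phases}. A phase contains the same number $m\ge1$ of the times $\tau_i(a,b)$ for every pair, and the numbers $m$ add up to $s+1$.

We may further assume that, in each phase, all quadruples $(a,a',b,b')$ with $a<a'$ and $b<b'$ start with the same sign and have the same number $c$ of events. The numbers $c$ add up to at most $s$. So there is a phase with $c<m$, which we now fix.

\medskip
\noindent{\bf Case (a): $m=1$.}
Then $c=0$, and $\chi(a,a',b,b')$ has one value $\sigma$ throughout the phase. Take $a_1<a_2<a_3$ and $b_1<b_2<b_3$. Since $\chi$ is alternating, $\chi(a_2,b_2,x,y)=-\sigma$ for each of
$$
(x,y)=(a_3,b_3),\ (b_3,a_1),\ (a_1,b_1),\ (b_1,a_3).
$$
So these four points surround the line $a_2b_2$, and $a_2b_2$ is never an edge during the phase. This contradicts $m=1$.

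\medskip
\noindent{\bf Case (b): $2\le m\le4$.}
Each of the $m-1$ families of intervals inside the phase is sorted. Consecutive families share endpoints, so all are sorted in the same way, say increasingly by $A$. Keep every third point of $A$. Then the times $\tau_i(a,b)$ of the phase, for fixed $a$, span an interval $J_a$, and the intervals $J_a$ are disjoint and increasing. We keep these intervals fixed from now on.

We may assume that every quadruple with $a<a'$ and $b<b'$ has exactly $c_1$ events in $J_a$ and exactly $c_2$ events in $J_{a'}$. Thus
\begin{equation}\label{Eq:Deficit}
c_1+c_2<m.
\end{equation}

\smallskip
\noindent{\it Isolating one moving point.}
Shrink $B$ to a large constant size, keeping $A$ much larger. For $a\in A$, record which signs $a$ forms with each ordered triple of $X\cup B$ at times before $J_a$, and which at times after $J_a$. We may assume that all points of $A$ have the same record.

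Let $a_1$ and $a_3$ be the first and last points of $A$, and put $W=X\cup\{a_1,a_3\}$. Choose $a_2$ between them so that $W\cup B$ has no event in $J=J_{a_2}$. Finally, shrink $B$ to points $b_1<\dots<b_{12}$ with the following uniformity. At the start of $J$, the sign of a quadruple of $W\cup B\cup\{a_2\}$ does not change when its points in $B$ are replaced by others in the same order.

\smallskip
\noindent{\it The triangulation $D(W\cup B)$.}
This graph is constant during $J$. All increasing quadruples of $B$ have the same sign, so $\conv B$ is a cyclic polytope. Its edges join consecutive points or are incident to $b_1$ or $b_{12}$.

By (F2) and uniformity, a point of $W\cup\{b_1,b_{12}\}$ is adjacent to all of $b_5,\dots,b_8$ or to none of them. By planarity, at most two points are adjacent to all four. Likewise the edges $b_jb_{j+1}$, for $4\le j\le8$, are all present or all absent. They are present, since every vertex has degree at least three. The points $b_{j-1}$ and $b_{j+1}$ are not adjacent, so they are separated on both sides in the cycle of neighbours of $b_j$.

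Hence there are two points $x,y$ such that, for $5\le j\le8$, the facets at $b_j$ are exactly $b_jb_{j\pm1}x$ and $b_jb_{j\pm1}y$.

\smallskip
\noindent{\it Counting excursions.}
For $4\le j\le8$, let $E_j$ be the set of times in $J$ at which $a_2$ sees $b_jb_{j+1}x$ or $b_jb_{j+1}y$. By (F3), for $5\le j\le8$, the edge $a_2b_j$ belongs to $D((W\cup B)+a_2)$ exactly during $E_{j-1}\cup E_j$. By (F1), this union has at least $m$ components.

By uniformity, the start of $J$ lies in all the sets $E_j$ or in none. Every component of $E_{j-1}\cup E_j$ that does not contain the start of $J$ begins with a component of $E_{j-1}$ or of $E_j$, at a flip that creates $a_2b_j$. A flip creates only one edge. So the five sets $E_j$ have at least $4m$ components in total. Since $m\le4$, one of them has at least $m$ components. Fix this $j$.

Say that $z$ is {\it ahead} of $z'$, and $z'$ is {\it behind} $z$, if $\chi(b_j,b_{j+1},z',z)>0$. The points of $W\cup B$ other than $b_j,b_{j+1}$ lie in a wedge around the line $b_jb_{j+1}$, so this relation orders them linearly. The extreme points are $x$ and $y$; say that $x$ is ahead of all the others. The set $E_j$ consists of the times when $a_2$ is outside the wedge.

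Each component of $E_j$ has an endpoint in the interior of $J$. Near that endpoint, $a_2$ is ahead of all these points or behind all of them. Label the component {\it forward} or {\it backward} accordingly, choosing one label if both apply. Let $p^+$ and $p^-$ be the numbers of components with these labels, so that $p^++p^-\ge m$.

Between two forward components $a_2$ is behind $x$. Hence the quadruple $b_j,b_{j+1},x,a_2$ has at least $2(p^+-1)$ events in $J$, and $p^+\le2$.

Suppose that $p^+=2$ and $x\in X\cup B$. During $J$, which precedes $J_{a_3}$ and follows $J_{a_1}$, both $a_3$ and $a_1$ are behind $x$. Since $a_1,a_2,a_3$ have the same record, $a_2$ is behind $x$ at some time before $J$ and at some time after $J$. This gives four events, which is impossible. So $p^+=2$ forces $x\in\{a_1,a_3\}$. Symmetrically, $p^-\le2$, and equality forces $y\in\{a_1,a_3\}$.

During $J$, the quadruples formed by $b_j,b_{j+1},a_2$ with $a_3$ and with $a_1$ have $c_1$ and $c_2$ events, respectively. We conclude the following.
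\begin{itemize}
\item If $p^+=2$ or $p^-=2$, then $\max(c_1,c_2)\ge2$.
\item If $p^+,p^-\ge1$, then $c_1,c_2\ge1$.
\item If $p^+=p^-=2$, then $\{x,y\}=\{a_1,a_3\}$, so $c_1,c_2\ge2$.
\end{itemize}
In every case $c_1+c_2\ge p^++p^-\ge m$, contrary to (\ref{Eq:Deficit}). $\Box$

\section{Proof of Theorem \ref{Thm:Runs}}\label{Sec:Runs}

\paragraph{Overview.}
Assuming that the runs are long on average, we find a non-planar graph of bounded size, all of whose edges appear in each of many disjoint time intervals. Its vertices then have too many events.

Kostochka and Pyber \cite{KP} proved that, for $0<\delta<1$, every graph with $w$ vertices and at least $4^{25}w^{1+\delta}$ edges contains a subdivision of $K_5$ with $O(1/\delta)$ vertices. Let $h$ be this bound for $\delta=\eps/20$, and put
$$
g=\lceil20/\eps\rceil,\quad r=6g\binom h4,\quad T=\lceil Z^{\eps/2}\rceil,\quad \Lambda=\lceil\log^2Z\rceil,\quad d_i=T\Lambda^i\ \ (0\le i\le r).
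$$
Trivially $|\F|\le ZS$, so we may assume that $Z$ is large in terms of $\eps$. Suppose, for a contradiction, that $|\F|>Z^\eps S$. Below, $\mathrm{polylog}\,Z$ stands for a power of $\log Z$ whose exponent depends only on $\eps$. Runs and groups always refer to the original set $\F$.

\paragraph{Regularizing the runs.}
For a flip $f$ and one of its six pairs $e$, let $t_i(f,e)$ be the time of the $d_i$-th flip after $f$ in its run of $e$. Discard $f$ if some $t_r(f,e)$ is undefined. This removes at most $d_rS=o(|\F|)$ flips.

For $b\in e$, let $\ell_i(f,e,b)$ be the number of flips in the group of $f$ at $b$ that occur after $f$ and not after $t_i(f,e)$. Thus $1\le\ell_i\le Z$. Discard $f$ also if $\ell_{i+1}<4\ell_i$ for some $e$, $b$ and $i<r$.

To bound this loss, fix a run, $b$ and $i$, and index the flips by their positions $x$ in the run. Then $\ell_{i+1}(x)=\sum_{y=0}^{\Lambda-1}\ell_i(x+yd_i)$. Among $\Lambda$ consecutive members of a residue class modulo $d_i$, at most seven failing positions have $\ell_i$ in a given range $[2^z,2^{z+1})$, since the first of eight would not fail. So a fraction $O(\log Z/\Lambda)$ of the run fails. At least half of $\F$ therefore survives.

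\paragraph{Slow pairs and apexes.}
The {\it slow pair} of a surviving flip $f$ is a pair $e$ that maximizes $t_0(f,e)$. Name its points $b,c$ in some order, and abbreviate $t_i(f)=t_i(f,bc)$.

Split each run into {\it blocks} of $T$ consecutive flips, the last of which may be shorter. There are at most $6|\F|/T+S=O(|\F|/T)$ blocks. In a block of $bc$, consider the flips whose slow pair is $bc$. Their other two points form a multigraph with at most $T$ edges, of multiplicity at most three. Choose as the {\it apex} of each flip an endpoint of smaller degree. Fewer than $2\sqrt T$ points have degree above $\sqrt T$, so a point is chosen at most $6\sqrt T$ times in the block.

The {\it type} of $f$ consists of the numbers $\lfloor\log_2\ell_i(f,bc,b)\rfloor$ and $\lfloor\log_2\ell_i(f,bc,c)\rfloor$, for $0\le i\le r$. Keep only the flips of the most frequent type. There are at least $|\F|/\mathrm{polylog}\,Z$ of them.

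\paragraph{An auxiliary graph.}
A {\it node} is a block together with a choice of one point of its pair as the apex. Take a left and a right copy of each node. A kept flip with apex $a$ and slow pair $(b,c)$ becomes an edge, which joins the left copy of its block of $ab$ to the right copy of its block of $ac$, both with apex $a$. This multigraph has a connected subgraph $G$ of minimum degree at least $T/\mathrm{polylog}\,Z$. All flips of $G$ have the same apex $a$ and lie in one group of $a$, so they involve at most $3Z$ other points.

We prove two properties for a left node of $G$, which is a block of some pair $ab$. Right nodes are symmetric.

\smallskip
\noindent(1) {\it The flips at the node have at least $Z^{\eps/5}$ distinct slow pairs.}
Let $t^*$ be the time of the last flip of the block. A flip $f$ at the node satisfies $t^*\le t_0(f,ab)\le t_0(f)$. So the run of its slow pair $bc$ spans $t^*$, and by (ii) at most four runs occur for a given $c$. In each of them, the flips at the node come within $T$ positions of the earliest one, so they lie in two blocks. Each $c$ therefore occurs at most $48\sqrt T$ times, and (1) follows from the degree bound.

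\smallskip
\noindent(2) {\it Any two flips $f,f'$ at the node satisfy $t_i(f)<t_{i+1}(f')$, for $0\le i<r$.}
Both lie in the same group of $b$, and we measure time by the rank in this group. The common type gives powers of two $\mu_i$ such that $\mu_i\le\ell_i<2\mu_i$ for the slow pairs of both flips, and $\mu_{i+1}\ge4\mu_i$. The later of the two flips occurs no later than the time $t_0$ of the earlier one, so their ranks differ by less than $2\mu_0$. The rank at time $t_i(f)$ thus exceeds the rank of $f'$ by less than $2\mu_0+2\mu_i\le\mu_{i+1}$. This proves (2).

\paragraph{A non-planar graph that recurs.}
Fix a node of $G$. Let $W_i$ be the set of non-apex points of the nodes within distance $i$ of it. Since $1\le|W_i|\le3Z$, there is $i<g$ with $|W_{i+1}|\le(3Z)^{1/g}|W_i|$.

Consider the flips incident to nodes within distance $i$. By (1), their slow pairs form a simple graph on $W_{i+1}$ with at least
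$$
\tfrac12Z^{\eps/5}|W_i|\ge4^{25}|W_{i+1}|^{1+\eps/20}
$$
edges. It contains a subdivision $H$ of $K_5$ on a set $Q$ of at most $h$ points. Choose one of the above flips for each edge of $H$.

Any two chosen flips are linked by a chain of at most $2g$ steps, in which consecutive flips share a node. By (2), they satisfy $t_m(f)<t_{m+2g}(f')$ for $0\le m\le r-2g$. For each $m=0,2g,4g,\dots,r$, take the interval spanned by the times $t_m(f)$ of the chosen flips. These $3\binom h4+1$ closed intervals are disjoint, and remain so after a slight enlargement. In each enlarged interval, every edge of $H$ belongs to $D(P)$ at some time.

One of the intervals contains no event of $Q$, so $D(Q)$ is constant there. By (F1), this planar graph contains $H$, a contradiction. $\Box$

\section{The Lower Bound}\label{Sec:Lower}

We use the familiar device of making linearly many edges observe the same envelope. The points are placed so that all other quadruples also respect the bound $s$.

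Put $m=\lfloor n/2\rfloor$. Every Davenport--Schinzel sequence is realized by an envelope of continuous functions \cite{SA}, which can be taken smooth and generic. So there are smooth positive functions $f_1,\dots,f_m$ on $[0,1]$ whose upper envelope has $\lambda_s(m)$ pieces, and any two of which meet at most $s$ times, transversally and in $(0,1)$. Fix a time inside each piece.

Each point of $P$ has a fixed abscissa $x$ and a function $z(t)$, and its position is
$$
\left(x,\ \eps\,(x^2+\delta z(t))\right).
$$
There are $n-m$ stationary points $b_j$, with $z=0$ and increasing abscissae $x_j\in(1,2)$. There are $m$ moving points $a_i$, with $z=f_i$ and abscissae $3+\kappa^i$. We choose $\kappa>0$, then $\delta>0$, and then $\eps>0$ sufficiently small. For small $\delta$ the points form a strictly convex chain at all times. So no three are collinear, and each $b_jb_{j+1}$ is a hull edge.

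\paragraph{The number of co-circularities of a quadruple.}
Four points of the parabola $y=\eps x^2$ are co-circular only if their abscissae add up to zero. So four stationary points are never co-circular.

For any other quadruple, divide the co-circularity determinant $\det[1,x,y,x^2+y^2]$ by $\eps$. As $\eps\to0$, the quotient converges in $C^1[0,1]$ to a nonzero constant multiple of
$$
\sum_p\frac{z_p(t)}{\prod_{p'\ne p}(x_p-x_{p'})},
$$
where $p,p'$ range over the quadruple. With one moving point this sum never vanishes.

With at least two moving points, let $i<i'$ be the two largest indices. As $\kappa\to0$, the ratio of the coefficients of $f_i$ and $f_{i'}$ tends to $-1$, and the other coefficients become negligible in comparison. So the normalized sum converges to $f_i-f_{i'}$ in $C^1[0,1]$. Hence every quadruple is co-circular at most $s$ times, each time transversally. A small generic perturbation makes the times distinct.

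\paragraph{The number of flips.}
Consider the chosen time in a piece where $f_i$ is largest. As $\eps\to0$, the disc through $b_j,b_{j+1},a_i$ becomes, in the coordinates $(x,z)$, the region $z>c(x-x_j)(x-x_{j+1})$ for some $c>0$. The other stationary points lie strictly below this region. If $\kappa$ is small, so do the other moving points. Hence $b_jb_{j+1}a_i$ is the unique Delaunay triangle on the hull edge $b_jb_{j+1}$.

The triangle on each of these $n-m-1$ edges thus changes at least $\lambda_s(m)-1$ times. A flip affects the triangles of at most four hull edges, so $N_s(n)=\Omega(n\lambda_s(n))$. Since $\lambda_2(n)=2n-1$ and $\lambda_3(n)=\Theta(n\alpha(n))$ \cite{HS,SA}, the proof of Theorem \ref{Thm:Main} is complete. $\Box$

\end{document}
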